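\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Julia}{\mathcal J}

\begin{document}

\title[Herman rings in algebraic families]{Algebraic families of rational maps with codimension at most $d-3$ have Herman rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every algebraic family of rational maps of degree $d$ with codimension $c\leq d-3$ contains maps with Herman rings. In fact, the maps with $d-2-c$ cycles of Herman rings of any given period and any given Brjuno rotation numbers are Zariski dense in the family. The bound on the codimension is sharp in every degree.
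\end{abstract}

\maketitle

\section{Introduction}

Let $f:\EC\to\EC$ be a rational map of degree $d\geq 2$ with Julia set $\Julia(f)$. A periodic Fatou component of $f$ is a \textit{rotation domain} if its first return map is conformally conjugate to an irrational rotation. It is a \textit{Siegel disk} if it is simply connected, and a \textit{Herman ring} otherwise. We consider rotation numbers up to sign. A Siegel disk is detected by the multiplier of its center, which is an algebraic function of the coefficients of $f$. A Herman ring has no center, and the question of whether a family of maps contains one has usually been treated one family at a time.

On the negative side, there are no Herman rings for quadratic maps \cite{Shi87}, for bi-critical maps \cite{Mil00}, for Newton maps of polynomials \cite{Shi09}, or for regularly ramified maps \cite{HX19}; see also \cite{Yan17}. Recently Fu, Su and Yang \cite{FSY26} excluded them for all maps with at most three critical values. On the positive side, Herman found them in families of Blaschke products \cite{Her79}. Shishikura \cite{Shi87} proved that a map of degree $d$ has at most $d-2$ cycles of Herman rings and that this number is attained, and he constructed rings of every period. Yang \cite{Yan22} located periodic rings in explicit families.

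In this paper we give a criterion which applies to all algebraic families and depends only on the dimension. Let $\Rat_d\subset\PP^{2d+1}$ be the space of rational maps of degree $d$. By an \textit{algebraic family} we mean an irreducible, Zariski locally closed subvariety of $\Rat_d$. It need not be invariant under conjugation, and its equations need not have any dynamical meaning. Recall that an irrational number with convergents $p_n/q_n$ is a \textit{Brjuno number} if $\sum(\log q_{n+1})/q_n<\infty$.

\begin{main}
Let $X\subset\Rat_d$ be an algebraic family of codimension $c\leq d-3$, and put $k=d-2-c$. Let $p\geq1$, and let $\theta_1,\ldots,\theta_k$ be Brjuno numbers. Then the maps in $X$ having $k$ distinct cycles of Herman rings of period $p$, with rotation numbers $\theta_1,\ldots,\theta_k$, form a Zariski dense subset of $X$.
\end{main}

Thus $d-3$ polynomial equations which have a solution in $\Rat_d$ always have a solution with a Herman ring. Likewise, every subvariety of dimension greater than $d$ in the moduli space $\Rat_d/\mathrm{PSL}_2(\C)$ contains Herman rings. The Brjuno condition cannot be relaxed, by Geyer's proof of Douady's conjecture \cite{Gey26} and Shishikura's surgery. The bound on $c$ is also sharp, and so is the number $k$ for rings of period one.

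\begin{thm}\label{thm:sharp}
For $0\leq c\leq d-2$, the maps in $\Rat_d$ having a point of local degree at least $c+2$ form an algebraic family $X_c$ of codimension $c$. Each map in $X_c$ has at most $d-2-c$ invariant Herman rings. The maps in $X_{d-2}$ have no Herman rings of any period.
\end{thm}

Hence the least codimension of a family without Herman rings is exactly $d-2$. The quadratic maps are the extremal family for $d=2$.

The Main Theorem has no analogue for Siegel disks. The maps with a Siegel disk of given period and rotation number lie in an algebraic hypersurface. Since $\Rat_d$ is affine, there are other hypersurfaces which miss them entirely. For Herman rings of given period and Brjuno rotation number, no hypersurface contains them all when $d\geq3$, and no hypersurface misses them when $d\geq4$.

If $f\in\Rat_d$ has $q$ critical values, the rational maps $h_1\circ f\circ h_2$, where $h_1$ and $h_2$ are orientation-preserving homeomorphisms of $\EC$, form the Hurwitz space of $f$. This is an algebraic family of dimension $q+3$, hence of codimension $2d-2-q$. We obtain the following counterpart of \cite{FSY26}.

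\begin{cor}
If $f\in\Rat_d$ has $q>d$ critical values, then its Hurwitz space contains maps with $q-d$ cycles of Herman rings, of any given period and any given Brjuno rotation numbers.
\end{cor}

This fails for $q=d$, since the Hurwitz space of a generic polynomial is contained in $X_{d-2}$.

A main reason for excluding Herman rings is to prove that Julia sets are connected. Our method also limits the size of the families in which this can succeed.

\begin{thm}\label{thm:conn}
Every algebraic family in $\Rat_d$ of codimension at most $d-2$ contains a map whose Julia set is disconnected.
\end{thm}

This is sharp for $d=2$, because quadratic maps with a superattracting cycle of period two have connected Julia sets \cite{Mil93}. In general the conjugates of Newton maps form a family of codimension $d$ with connected Julia sets \cite{Shi09}. We do not know whether codimension $d-1$ is possible when $d\geq3$.

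The proof of the Main Theorem has two parts. We first treat the full space $\Rat_{k+2}$. We insert a small pole inside $k$ nested rotation domains. Its effect on the $k$ rotation numbers is measured by $k$ functions of its position, and these are algebraically independent because they have nested natural boundaries. This gives Zariski density. We then observe that \textit{every} map of degree $d-c$ is a degenerate limit of maps in $X$, and we lift the rings from the boundary of $X$ into $X$.

The analytic input is Risler's theorem \cite{Ris99,GY22}. Obtaining Herman rings by perturbing a rotation goes back to Arnold and Herman; see \cite{Her84}, and see \cite{BFGH05} for rings which degenerate to a Siegel disk. We use the description of degenerate maps by holes from \cite{DeM05}. Such degenerations were recently applied to the independence of multipliers in \cite{Gor26}. The last assertion of Theorem \ref{thm:sharp} is proved by the argument of \cite{FSY26}.

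\section{Proof of the Main Theorem}

Let $\Pi_r:=\{w\in\C/\Z:|\im w|<r\}$ and $R_\theta(w):=w+\theta$. Let $\mathcal D_r$ be the space of maps $w\mapsto w+u(w)$, where $u$ is holomorphic on $\Pi_r$ and continuous on its closure, with the supremum norm. We use Risler's theorem in the form given by Goncharuk and Yampolsky.

\begin{thm}[{\cite{Ris99}, \cite[\S1.2]{GY22}}]\label{thm:risler}
Let $\theta$ be a Brjuno number and $r>0$. There exist $\delta>0$ and a complex submanifold $\mathcal W\ni R_\theta$ of codimension one in a neighborhood of $R_\theta$ in $\mathcal D_r$ with the following property. Each $F\in\mathcal W$ satisfies $F\circ\psi_F=\psi_F\circ R_\theta$ for a univalent map $\psi_F:\Pi_\delta\to\Pi_r$ which fixes $0$ and is homotopic to the inclusion.
\end{thm}

\begin{lem}\label{lem:persist}
For $1\leq i\leq k$, let $x\mapsto F_{i,x}\in\mathcal D_r$ be holomorphic on a complex manifold, with $F_{i,x_0}=R_{\theta_i}$ and $\theta_i$ a Brjuno number. Suppose that the linear forms
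\begin{equation}\label{eq:form}
 L_i(v):=\int_0^1\partial_vF_{i,x}(w)\,dw
\end{equation}
on the tangent space at $x_0$ are independent. Then there is a complex submanifold $M\ni x_0$, with tangent space $\bigcap_i\ker L_i$ at $x_0$, such that for $x\in M$ each $F_{i,x}$ is conjugate to $R_{\theta_i}$ by a univalent map $\psi_{i,x}$ on a fixed strip $\Pi_\delta$. As $x\to x_0$ in $M$, we have $\psi_{i,x}\to\mathrm{id}$, and the forms \eqref{eq:form} of the families $x'\mapsto\psi_{i,x}^{-1}\circ F_{i,x'}\circ\psi_{i,x}$ at $x'=x$ tend to $L_i$.
\end{lem}

\begin{proof}
The maps $\psi_F$ in Theorem \ref{thm:risler} form a normal family. Any limit as $F\to R_\theta$ commutes with $R_\theta$ and fixes $0$, so $\psi_F\to\mathrm{id}$. Let $F_s=R_\theta+su+o(s)$ be a curve in $\mathcal W$. Integrating the conjugacy equation over $\R/\Z$ gives
\[
 0=s\int_0^1u(\psi_{F_s}(w))\,dw+o(s).
\]
Hence the tangent hyperplane of $\mathcal W$ at $R_\theta$ is $\{u:\int_0^1u=0\}$. So $\mathcal W$ is locally the zero set of a holomorphic function $\ell_\theta$ whose differential at $R_\theta$ is $u\mapsto\int_0^1u$. Take $M:=\{x:\ell_{\theta_i}(F_{i,x})=0\text{ for all }i\}$. The last assertion follows from $\psi_{i,x}\to\mathrm{id}$.
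\end{proof}

A \textit{rotation curve} of type $(p,\theta)$ for a rational map $f$ is a curve $\gamma=\phi(\R/\Z)$ such that $\phi$ is univalent on some strip, $f^p\circ\phi=\phi\circ R_\theta$, and $\gamma,f(\gamma),\ldots,f^{p-1}(\gamma)$ are pairwise disjoint. Such a curve is one of the invariant circles of a rotation domain of exact period $p$ and rotation number $\theta$.

Let $(f_x)$ be a family of rational maps with $f_{x_0}=f$, such that $f_x(z)$ is holomorphic in $(x,z)$ for $x$ near $x_0$ and $z$ near the orbit of $\gamma$. The degree of $f_x$ may vary. The family $\phi^{-1}\circ f_x^p\circ\phi$ defines a form \eqref{eq:form}, which we denote by $L_\gamma$. If the orbit of $\gamma$ lies in $\C$, then the chain rule gives
\begin{equation}\label{eq:L}
 L_\gamma(v)=\sum_{j=0}^{p-1}\int_{f^j(\gamma)}\frac{w_j'(z)^2}{f'(z)}\,\partial_vf_x(z)\,dz,
 \text{\quad where } w_j:=(f^j\circ\phi)^{-1}.
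\end{equation}
We call rotation curves of $f\in\Rat_e$ \textit{independent} if their forms are linearly independent on $T_f\Rat_e$. By Cauchy's theorem applied to \eqref{eq:form}, this does not depend on which invariant circle is chosen in each rotation domain.

From now on we fix $k,p\geq1$ and Brjuno numbers $\theta_1,\ldots,\theta_k$, and put $\lambda_i:=e^{2\pi\ii\theta_i}$. After changing the signs of some $\theta_i$, we may assume that $\lambda_{i+1}\neq\lambda_i$ for $1\leq i<k$. For a Jordan curve $\gamma\subset\C$, let $\Int(\gamma)$ be the bounded disk it encloses. We say that rotation curves $\gamma_1,\ldots,\gamma_k$ of $f$, of types $(p,\theta_i)$ and with orbits in $\C$, form a \textit{chain} if
\begin{itemize}
\item $\infty$ lies in an attracting basin of $f$;
\item for $i<k$, we have $\gamma_{i+1}\subset\Int(\gamma_i)$, and $f$ has a pole between these two curves; and
\item for $0<j<p$ and all $i$, the disks $\Int(f^j(\gamma_i))$ and $\Int(\gamma_1)$ have disjoint closures.
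\end{itemize}

\begin{lem}\label{lem:chain}
The curves of a chain lie in $k$ distinct cycles of rotation domains. If $f$ has a pole in $\Int(\gamma_k)$, then all these domains are Herman rings.
\end{lem}

\begin{proof}
No rotation domain contains $\infty$ or a pole. Two invariant circles of one rotation domain bound an annulus in that domain. But the annulus between $\gamma_i$ and $\gamma_{i'}$ contains a pole for $i\neq i'$, and the annulus between $\gamma_i$ and $f^j(\gamma_{i'})$ contains $\infty$ for $0<j<p$. This proves the first assertion. Under the second hypothesis, each side of $\gamma_i$ contains a pole or $\infty$, so $\gamma_i$ does not lie in a Siegel disk.
\end{proof}

\begin{lem}\label{lem:model}
Some map $g\in\Rat_{k+1}$ has a chain of independent rotation curves.
\end{lem}

\begin{proof}
There is a quadratic polynomial $z^2+\kappa$ with a cycle of exact period $p$ and multiplier $\lambda_1$, and the derivative of this multiplier with respect to $\kappa$ is nonzero \cite{DH85,Lev09}. Write $P_{b,\beta}(z):=b+z(z+\beta)$. After moving a point of the cycle to $0$, the polynomial becomes $P:=P_{b_0,\beta_0}$ with $\beta_0\neq0$. Since also $\lambda_1\neq1$, the map $(b,\beta)\mapsto\big(P_{b,\beta}^p(0),(P_{b,\beta}^p)'(0)\big)$ is locally invertible at $(b_0,\beta_0)$.

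For $\tau$ near $0$ and $a_j$ near $\lambda_{j+1}/\lambda_j\neq1$, put
\[
 G(z):=b+z(z+\beta)B(z),\text{\quad where } B(z):=\prod_{j=1}^{k-1}\frac{z-a_j\tau^{2j}}{z-\tau^{2j}}.
\]
For $\tau\neq0$, this map has degree $k+1$, a superattracting fixed point at $\infty$, and poles at $\tau^{2j}$ for $1\leq j<k$.

The points $P(0),\ldots,P^{p-1}(0)$ are nonzero. So for $z$ near $b_0$ the map $T:=G^{p-1}$ is holomorphic in $z$ and in all the parameters, including at $\tau=0$. By the implicit function theorem, for $\mu$ near $\lambda_1$ the equations
\[
 T(b)=0\text{\quad and\quad}\beta\,T'(b)=\mu
\]
determine $(b,\beta)$ as a holomorphic function of $(\tau,\mu,a)$.

Let $1\leq i\leq k$ and $1/2<|\zeta|<2$. The function $B(\tau^{2i-1}\zeta)$ extends holomorphically to $\tau=0$ with value $a_1\cdots a_{i-1}$. Hence $\tau^{1-2i}G^p(\tau^{2i-1}\zeta)$ extends holomorphically to $\tau=0$ with value $\mu a_1\cdots a_{i-1}\zeta$. In the coordinate $\zeta=e^{2\pi\ii w}$ we obtain $k$ families in some $\mathcal D_r$. They pass through the rotations $R_{\theta_i}$ at $\tau=0$, $\mu=\lambda_1$, $a_j=\lambda_{j+1}/\lambda_j$. In the directions $(\mu,a)$, their forms are the differentials of $(2\pi\ii)^{-1}\log(\mu a_1\cdots a_{i-1})$, which are independent.

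Thus the manifold $M$ of Lemma \ref{lem:persist} is a graph over $\tau$. Take a point of $M$ with $\tau\neq0$ small, and let $g$ be the corresponding map. It has rotation curves $\gamma_i$ of types $(p,\theta_i)$ such that $\tau^{1-2i}\gamma_i$ is close to the unit circle and $g^j(\gamma_i)$ is close to the point $P^j(0)$. They form a chain. They are independent by the last assertion of Lemma \ref{lem:persist}.
\end{proof}

Fix this map $g$ and its chain. For $h\in\Int(\gamma_k)$, let $C_i(h)$ be the value of $L_{\gamma_i}$ on the variation $\partial_vf_x(z)=1/(z-h)$. It is given by \eqref{eq:L}.

\begin{lem}\label{lem:indep}
The functions $h,C_1(h),\ldots,C_k(h)$ are algebraically independent over $\C$.
\end{lem}

\begin{proof}
Let $U_i$ be the rotation domain containing $\gamma_i$, and put
\[
 \Omega_i:=U_i\cup\Int(\gamma_i)\text{\quad and\quad}A_i:=U_i\setminus\overline{\Int(\gamma_i)}.
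\]
Then $\Omega_i$ is a bounded simply connected domain, so $\partial\Omega_i\subset\Julia(g)$ is a nondegenerate continuum. By Lemma \ref{lem:chain}, we have $\overline\Omega_i\subset\Omega_{i-1}$ for $i\geq2$, and $\overline\Omega_1$ misses the curves $g^j(\gamma_i)$ with $0<j<p$. Let $\Omega_0\subset\C$ be a connected open neighborhood of $\overline\Omega_1$ which also misses these curves.

Fix $i$, let $\phi$ parametrize $\gamma_i$, and write $w_0=\phi^{-1}$ as in \eqref{eq:L}. The terms of $C_i$ with $j\neq0$ are holomorphic on $\Omega_0$. In the term with $j=0$ we can push the contour outwards through $A_i$. Hence $C_i$ extends holomorphically to $\Omega_i$, and by the residue theorem
\begin{equation}\label{eq:jump}
 C_i=\pm2\pi\ii\,\frac{(w_0')^2}{g'}+E_i\text{\quad on }A_i,
\end{equation}
where $E_i$ is holomorphic on a neighborhood of $\partial\Omega_i$. The functions $h,C_1,\ldots,C_{i-1}$ are holomorphic on $\Omega_{i-1}$. So it suffices to show that $C_i$ is transcendental over the field of meromorphic functions on $\Omega_{i-1}$.

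Suppose not. Outside a discrete subset of $\Omega_{i-1}$, the roots of the minimal polynomial of $C_i$ are locally holomorphic. By \eqref{eq:jump}, there are a disk $D$ centered on $\partial\Omega_i$ and finitely many holomorphic functions $Q_\nu\not\equiv0$ on $D$ such that, on each component of $D\cap A_i$, the function $(w_0')^2$ equals some $Q_\nu$. Since $\partial\Omega_i$ has no isolated points, there is a point $y\in D\cap\partial\Omega_i$ at which no $Q_\nu$ vanishes. Choose $z_n\in A_i$ tending to $y$ such that $(w_0')^2=Q_\nu$ near each $z_n$, with $\nu$ fixed. Let $W$ be a primitive of $\sqrt{Q_\nu}$ near $y$. It is locally invertible at $y$.

The map $\phi$ extends to a conformal isomorphism onto $A_i$ from a strip of finite height, say $\{0<\im w<\eta\}$. The points $\xi_n:=\phi^{-1}(z_n)$ satisfy $\im\xi_n\to\eta$, and near $\xi_n$ we have
\[
 \phi(w)=W^{-1}\big(W(z_n)\pm(w-\xi_n)\big).
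\]
For large $n$, the right-hand side is defined on a disk about $\xi_n$ whose radius does not depend on $n$. So $\phi$ extends across an arc of the circle $\{\im w=\eta\}$. By the equation
\[
 \phi(w+m\theta_i)=g^{mp}(\phi(w)),
\]
it extends meromorphically to a strip $\{0<\im w<\eta'\}$ with $\eta'>\eta$, and the equation holds there. The iterates $g^{mp}$ are then equicontinuous on the image of this strip. This image is an open set containing $y\in\Julia(g)$, which is a contradiction.
\end{proof}

Let $\mathcal H\subset\Rat_{k+2}$ be the set of maps having independent rotation curves of types $(p,\theta_1),\ldots,(p,\theta_k)$ which lie in $k$ distinct cycles of Herman rings.

\begin{lem}\label{lem:dense}
The set $\mathcal H$ is Zariski dense in $\Rat_{k+2}$.
\end{lem}

\begin{proof}
Let $u\mapsto G_u$ be an affine chart of $\PP^{2k+3}\supset\Rat_{k+1}$ with $G_0=g$, and consider
\[
 f_{u,\varepsilon,h}(z):=G_u(z)+\frac{\varepsilon}{z-h}.
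\]
By partial fractions, these maps cover a Zariski open subset of $\Rat_{k+2}$. Their homogeneous coefficients are polynomials in $(u,\varepsilon,h)$. Suppose that $\mathcal H$ is not Zariski dense. Then there is a polynomial $\Phi(u,\varepsilon,h)\neq0$ which vanishes whenever $f_{u,\varepsilon,h}\in\mathcal H$.

Fix $h\in\Int(\gamma_k)$ which is not a pole of $g$. The forms of $\gamma_1,\ldots,\gamma_k$ for the family $(u,\varepsilon)\mapsto f_{u,\varepsilon,h}$ at $(0,0)$ are the components of $L(u)+\varepsilon C(h)$. Here $C=(C_1,\ldots,C_k)$, and $L$ is a linear map onto $\C^k$ by Lemma \ref{lem:model}. Lemma \ref{lem:persist} gives a manifold $M_h$ through $(0,0)$ with tangent space
\[
 \{(u,\varepsilon):L(u)+\varepsilon C(h)=0\}.
\]
In particular, $\varepsilon$ does not vanish identically on $M_h$.

Take $(u,\varepsilon)\in M_h$ near $(0,0)$ with $\varepsilon\neq0$. Then $f_{u,\varepsilon,h}$ has degree $k+2$. The perturbed curves form a chain, and the innermost one surrounds the pole $h$. Their forms are close to $L$ in the directions $u$, so they are independent. By Lemma \ref{lem:chain} we have $f_{u,\varepsilon,h}\in\mathcal H$. Hence $\Phi(\cdot,\cdot,h)$ vanishes on $M_h$ near $(0,0)$.

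Let $\Phi_m\neq0$ be the part of $\Phi$ of lowest degree in $(u,\varepsilon)$. For each $h$ as above, it vanishes on the tangent space of $M_h$. In linear coordinates $u=(u',u'')$ with $u'=L(u)$, this gives
\[
 \Phi_m\big(-C(h),u'',1,h\big)=0\text{\quad for all }u''.
\]
By Lemma \ref{lem:indep}, the polynomial $\Phi_m(u',u'',1,h)$ is identically zero. Since $\Phi_m$ is homogeneous in $(u,\varepsilon)$, it is zero. This is a contradiction.
\end{proof}

We now pass to an arbitrary family. A point $[P:Q]\in\PP^{2d+1}$ is a pair of binary forms of degree $d$. It can be written uniquely as $H\cdot g:=[HP_0:HQ_0]$, where $g=P_0/Q_0$ is a rational map of some degree $e\leq d$, and $H\in\PP^{d-e}$ is a form of degree $d-e$. The zeros of $H$ are called \textit{holes}. The value $P(z)/Q(z)\in\EC$ depends holomorphically on $[P:Q]$ and $z$, as long as $z$ is not a hole. In particular, a repelling or attracting cycle of $g$ which contains no hole persists for all points of $\PP^{2d+1}$ near $H\cdot g$.

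\begin{lem}\label{lem:holes}
Let $X\subset\Rat_d$ be an algebraic family of codimension $c$, and let $Y\subsetneq X$ be Zariski closed. Suppose $2\leq e<d$ and $e\leq d-c$. Then there are a smooth variety $Z$, a nonempty smooth irreducible hypersurface $E\subset Z$, and a morphism $\pi:Z\to\PP^{2d+1}$ such that
\begin{itemize}
\item $\pi(Z\setminus E)\subset X\setminus Y$; and
\item $\pi(x)=H_x\cdot\rho(x)$ for $x\in E$, where $H:E\to\PP^{d-e}$ and $\rho:E\to\Rat_e$ are morphisms and $\rho$ is a submersion.
\end{itemize}
In particular, $\rho(E)$ is a nonempty Zariski open subset of $\Rat_e$.
\end{lem}

\begin{proof}
Let $\overline X$ be the closure of $X$ in $\PP^{2d+1}$. The morphism $m(g,H):=H\cdot g$ from $\Rat_e\times\PP^{d-e}$ to $\PP^{2d+1}$ is injective. For each $g$, the set $m(g,\PP^{d-e})$ is a projective linear subspace of dimension $d-e\geq c$, so it meets $\overline X$. Hence some irreducible component $V'$ of $m^{-1}(\overline X)$ dominates $\Rat_e$. Let $V$ be the closure of $m(V')$. Then $m:V'\to V$ is birational, and $V\neq\overline X$ because $e<d$.

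Let $\pi:Z\to\overline X$ be the normalized blow-up along $V$, and let $E$ be an irreducible hypersurface of $Z$ which dominates $V$. Composing $\pi$ with $m^{-1}$ gives rational maps $H$ and $\rho$ on $E$, and $\rho$ is dominant. Delete from $Z$ the following closed sets:
\begin{itemize}
\item the singular loci of $Z$ and $E$;
\item all irreducible components of $\pi^{-1}\big(\overline X\setminus(X\setminus Y)\big)$ other than $E$; and
\item the subset of $E$ on which $H$ or $\rho$ is undefined, or $\rho$ is not a submersion.
\end{itemize}
None of them contains $E$, since $Z$ is normal and $E$ has codimension one. What remains has the required properties.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $c=0$ the statement follows from Lemma \ref{lem:dense}. Let $c\geq1$, and let $Y\subsetneq X$ be Zariski closed. We need to find a map with the required rings in $X\setminus Y$.

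Apply Lemma \ref{lem:holes} with $e=d-c=k+2$. By Lemma \ref{lem:dense}, there is a point $x_0\in E$ such that $g:=\rho(x_0)\in\mathcal H$. Choose the rotation curves $\gamma_1,\ldots,\gamma_k$ in the Herman rings of $g$ so that the union $\Gamma$ of their orbits contains no hole of $\pi(x_0)$. Each of the $kp$ rings contains exactly one curve of $\Gamma$. Hence every component of $\EC\setminus\Gamma$ meets $\Julia(g)$. Choose in every component a repelling periodic point of $g$ whose cycle contains no hole.

For $x\in Z$, let $f_x$ be the rational map defined by $\pi(x)$. This family is holomorphic near $\{x_0\}\times\Gamma$, and $f_x=\rho(x)$ for $x\in E$. Since $\rho$ is a submersion and the $\gamma_i$ are independent, the forms $L_{\gamma_i}$ are independent on $T_{x_0}E$. Therefore the manifold $M\subset Z$ given by Lemma \ref{lem:persist} is transverse to $E$ at $x_0$. It contains points $x\notin E$ arbitrarily close to $x_0$.

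For such $x$, the map $f_x$ belongs to $X\setminus Y$ and has rotation curves of types $(p,\theta_1),\ldots,(p,\theta_k)$. Let $\Gamma_x$ be the union of their orbits. It is close to $\Gamma$, and the chosen repelling points persist, so every component of $\EC\setminus\Gamma_x$ meets $\Julia(f_x)$. If a curve of $\Gamma_x$ lay in a Siegel disk, or two of them lay in the same Herman ring, then some component of $\EC\setminus\Gamma_x$ would lie in the Fatou set. Thus the curves lie in $k$ distinct cycles of Herman rings.
\end{proof}

\section{Sharpness and connectivity}

We need the following result of Fu, Su and Yang.

\begin{lem}[{\cite[Lemma 2.3]{FSY26}}]\label{lem:FSY}
Let $\gamma$ be a rotation curve in a Herman ring of a rational map $f$, with orbit in $\C$. Let $U$ and $V$ be the bounded disks enclosed by two different curves of this orbit, with $\overline U\subset V$. Then no iterate of $f$ maps $V$ conformally onto $\EC\setminus\overline U$.
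\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The set $X_c$ is closed, since it is defined by the Wronskian having a zero of order at least $c+1$. Consider the pairs $(f,z_0)$ such that $f$ has local degree at least $c+2$ at $z_0$. They form a bundle over the space of pairs $(z_0,f(z_0))$. Its fiber is the irreducible variety of maps $z^{c+2}A(z)/B(z)$ of degree $d$ with $B(0)\neq0$, which has dimension $2d-1-c$. The projection to $X_c$ is finite-to-one, so $X_c$ is irreducible of codimension $c$.

Let $(f,z_0)$ be such a pair, and put $v:=f(z_0)$. Suppose that $f$ has $n\geq1$ invariant Herman rings. Choose an invariant circle in each of them, avoiding $v$. These circles cut $\EC$ into $n+1$ regions, each of which meets $\Julia(f)$. The map $f$ preserves every circle with its orientation. By the argument principle, a point $y$ off the circles has $m_S+\mathbf 1_S(y)$ preimages in a region $S$, where $m_S\geq0$ does not depend on $y$. If $m_S=0$, then $f(S)\subset S$, and $S$ lies in the Fatou set. So all $m_S$ are positive. Their sum is $d-1$, which gives $m_S\leq d-1-n$. Counting the preimages of $v$ in the region containing $z_0$, we obtain $c+2\leq d-n$.

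Now let $c=d-2$, and conjugate $f$ so that $z_0=\infty$. Then $f^{-1}(v)=\{\infty\}$. Suppose that $f$ has a cycle of Herman rings. Choose a cycle of rotation curves $(\gamma_j)_{j\in\Z/p\Z}$ in it which avoids $\infty$ and $v$, and put $D_j:=\Int(\gamma_j)$. The map $f:\gamma_j\to\gamma_{j+1}$ is a homeomorphism, and $D_j$ contains no preimage of $v$. By the argument principle, $f$ maps $D_j$ conformally onto the side of $\gamma_{j+1}$ which does not contain $v$.

We finish as in \cite{FSY26}. The map $f:\gamma_j\to\gamma_{j+1}$ reverses the counterclockwise orientation exactly when $v\in D_{j+1}$. So the number of disks $D_j$ containing $v$ is even. It is not zero, for otherwise $f^p(D_0)=D_0$ and $D_0$ would lie in the Fatou set. These disks are nested. Let $V$ be the largest one, and let $U$ be the next one along the cycle. Then $\overline U\subset V$, and an iterate of $f$ maps $V$ conformally onto $\EC\setminus\overline U$. This contradicts Lemma \ref{lem:FSY}.
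\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
There is a nonempty open set $\mathcal C\subset\Rat_2$ of maps whose Julia set is a Cantor set and whose Fatou set is the basin of an attracting fixed point. This settles the case $d=2$. For $d\geq3$, apply Lemma \ref{lem:holes} with $e=2$ and $Y=\emptyset$, and define $f_x$ as in the proof of the Main Theorem. The set $E'$ of points $x\in E$ such that some hole is a fixed point of $\rho(x)$ is Zariski closed.

\smallskip
\emph{Case 1: $E'\neq E$.} The set $\rho(E\setminus E')$ is nonempty and Zariski open. So $g:=\rho(x_0)\in\mathcal C$ for some $x_0\in E\setminus E'$. The iterated preimages of the holes form a countable set. Hence the basin of $g$ contains a Jordan curve $\gamma$ which separates $\Julia(g)$ and whose forward orbit avoids the holes. The attracting fixed point is not a hole. Therefore, for $x\in Z\setminus E$ near $x_0$, the curve $\gamma$ lies in an attracting basin of $f_x\in X$. Repelling periodic points persist on both sides of $\gamma$, so $\Julia(f_x)$ is disconnected.

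\smallskip
\emph{Case 2: $E'=E$.} The multipliers of the fixed points of $\rho(x)$ which are holes, for $x\in E$, form a constructible subset of $\C$. It is infinite, since a generic quadratic map has no fixed point with multiplier in a given finite set. So it has finite complement, and it contains $e^{2\pi\ii\theta}$ for some Brjuno number $\theta$. After conjugating $X$, we obtain $x_0\in E$ such that $0$ is both a hole and a Siegel fixed point of $g:=\rho(x_0)$ with rotation number $\theta$.

Let $\gamma$ be a small invariant circle around $0$ which avoids the holes. On the variation $\partial_vf_x=g$, the integrand in \eqref{eq:L} has a simple pole at $0$ and no other pole in $\Int(\gamma)$. So $L_\gamma\neq0$ on $T_g\Rat_2$, and hence on $T_{x_0}E$. By Lemma \ref{lem:persist}, there are points $x\in Z\setminus E$ arbitrarily close to $x_0$ such that $f_x\in X$ has a rotation curve $\gamma_x$ of period one close to $\gamma$.

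The denominator of $\pi(x_0)$ vanishes at $0$, and $f_x$ has degree $d$. So $f_x$ has a pole in $\Int(\gamma_x)$, and this disk is not invariant. The other side of $\gamma_x$ contains a repelling periodic point. Thus $\gamma_x$ lies in a Herman ring, and $\Julia(f_x)$ is disconnected.
\end{proof}

\end{document}
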